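\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\setenumerate{label=(\roman*),itemsep=0pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}[theorem]
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}

\title{$(2+o(1))k$-Connected Graphs are $k$-Ordered}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $f(k)$ be the least connectivity that guarantees a cycle through any $k$ given vertices in any given order. McCarty, Wang, and Yu proved that $f(4)=7$, while the best upper bound for general $k$ has been $10k$. We prove that $f(k)=(2+o(1))k$. The main step is to show that, for large $k$, every $(2+\eps)k$-connected graph with at least $C(\eps)k$ vertices is $k$-linked. We also show that $f(k)\ge 2k-1$ for all $k\ge4$, and that $f(k)\ge 2k+1$ for even $k\ge 6$.
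\end{abstract}

\textbf{Keywords:} $k$-ordered graphs; connectivity; linkages; rooted subdivisions

\section{Introduction}
Ng and Schultz \cite{NS} called a graph \emph{$k$-ordered} if every sequence of $k$ distinct vertices appears, in that order, on some cycle. Let $f(k)$ be the least integer such that all $f(k)$-connected graphs are $k$-ordered; see \cite{Faudree} for a survey. The order is irrelevant when $k\le3$. The next case was settled by McCarty, Wang, and X.~Yu, who matched a lower bound of Ellingham, Plummer, and G.~Yu \cite{EPY}.

\begin{theorem}[\cite{MWY}]\label{four}
Every $7$-connected graph is $4$-ordered, and so $f(4)=7$.
\end{theorem}

For general $k$, upper bounds have come from linkages. Given a graph $H$, a graph $G$ is \emph{$H$-linked} if every injection $V(H)\to V(G)$ extends to a subdivision of $H$ in $G$. Taking $H=C_k$ gives the $k$-ordered graphs, and taking a matching with $k$ edges gives the \emph{$k$-linked} graphs. If $g(k)$ is the least connectivity that forces a graph to be $k$-linked, then $f(k)\le g(k)$. The bound $g(k)\le 22k$ of Bollob\'as and Thomason \cite{BT} was lowered to $12k$ by Kawarabayashi, Kostochka, and G.~Yu \cite{KKY} and to $10k$ by Thomas and Wollan \cite{TW}. We know of no better published bound on $f(k)$ for large $k$. Our main result determines $f(k)$ asymptotically.

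\begin{theorem}\label{main}
For every $\eps>0$ and all sufficiently large $k$, every $(2+\eps)k$-connected graph is $k$-ordered. Moreover, $f(k)\ge2k-1$ for all $k\ge4$, and $f(k)\ge 2k+1$ for all even $k\ge6$. In particular, $f(k)=(2+o(1))k$.
\end{theorem}

No bound on $g(k)$ can give this. Indeed, J\o rgensen observed that $K_{3k-1}$ minus a matching with $k$ edges is not $k$-linked, so $g(k)\ge 3k-2$ (see \cite{FKMPW}). This example is small, and Thomassen has conjectured that all sufficiently large $(2k+2)$-connected graphs are $k$-linked. Fr\"ohlich, Kawarabayashi, M\"uller, Pott, and Wollan \cite{FKMPW} proved this with $2k+3$ for graphs that are very large compared with their tree-width. We need a statement of this kind that applies as soon as the number of vertices is a large multiple of $k$.

\begin{theorem}\label{large}
For every $\eps>0$ there is a constant $C$ such that, for all sufficiently large $k$, every $(2+\eps)k$-connected graph with at least $Ck$ vertices is $k$-linked.
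\end{theorem}

Theorem~\ref{main} follows by applying the next two results to cycles and paths.

\begin{theorem}\label{general}
For every $\eps>0$ and all sufficiently large $k$, the following holds. If $H$ has $k$ edges and no isolated vertices, then every $(\max\{2k,|H|+k\}+\eps k)$-connected graph is $H$-linked.
\end{theorem}

\begin{theorem}\label{lower}
Let $H$ be a bipartite graph with $m$ edges and no isolated vertices that is not complete bipartite. Then some $2m$-connected graph is not $H$-linked.
\end{theorem}

\subsection*{Proof Overview}
We first work with graphs on $O(k)$ vertices. In Section~\ref{s:thick} we show that, at a small cost in connectivity, such a graph may be taken to be the union of a forest and a ``thick'' graph, in which paths can be rerouted freely. In Section~\ref{s:almost} we use this structure to round fractional linkages, and so join all but a small fraction of the prescribed pairs. The remaining pairs will be joined through a random reservoir, which is the subject of Section~\ref{s:res}.

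To treat a graph of arbitrary size we look for a ``pocket'', a set of $O(k)$ vertices that is much larger than its neighborhood. In Section~\ref{s:pocket} we show that one pocket is enough to link $k$ pairs. In Section~\ref{s:find} we show that a large graph without a pocket has a dense minor or a highly connected subgraph of suitable size. The upper bounds are deduced in Section~\ref{s:upper} and Theorem~\ref{lower} is proved in Section~\ref{s:lower}. Section~\ref{s:conc} discusses what remains open.

\subsection*{Notation}
Graphs are finite and simple, and $|G|$ and $e(G)$ are the numbers of vertices and edges of $G$. For $W\subseteq V(G)$, the set $N(W)$ consists of the vertices outside $W$ with a neighbor in $W$, and $N[W]=W\cup N(W)$. A \emph{$P$--$Q$ path} meets $P$ only in its first vertex and $Q$ only in its last. A \emph{$z$--$Y$ fan} is a set of $z$--$Y$ paths that pairwise share only $z$. For real $x$, ``$x$-connected'' means $\lceil x\rceil$-connected.

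In Sections~\ref{s:thick}--\ref{s:upper}, constants such as $\eps,\eta,\gamma,C$ are fixed and $k$ is sufficiently large in terms of them. We assume $\eps,\eta,\gamma\le 1/10$ and $C\ge1$. Asymptotic notation refers to $k\to\infty$ and is uniform over the graphs considered, and \emph{whp} means with probability $1-o(1)$. All concentration statements follow from the bounded differences inequality \cite{McD}: a function of $O(k)$ independent choices, each of which affects it by $O(1)$, deviates from its mean by $\Omega(k)$ with probability $e^{-\Omega(k)}$.

\section{Thick Graphs and Forests}\label{s:thick}

\begin{definition}
A graph $\Gamma$ is \emph{$\eta$-thick} if, whenever $A,B\subseteq V(\Gamma)$ are disjoint and joined by at most $k^{3/2}$ edges, some set of at most $\eta k$ vertices meets all of those edges.
\end{definition}

Induced subgraphs of an $\eta$-thick graph are $\eta$-thick. We will use two theorems of Mader.

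\begin{theorem}[\cite{Mader1,Mader2}]\label{mader}
\leavevmode
\begin{enumerate}
\item Let $G$ be $\kappa$-connected, and call an edge $e$ critical if $G-e$ is not $\kappa$-connected. Then every cycle of critical edges contains a vertex of degree $\kappa$.
\item Every graph of average degree at least $4q$ has a $q$-connected subgraph.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{forest}
Let $G$ be $\kappa$-connected with $\kappa\ge k$, and let $U\subseteq V(G)$ with $|U|\le Ck$. Then $G$ has a $(\kappa-\eta k)$-connected spanning subgraph $G'$ such that $G'[U]$ is the union of an $\eta$-thick graph and a forest, both with vertex set $U$.
\end{lemma}
\begin{proof}
We may assume $|U|>\eta k$. Put $\xi=\eta/(4C)$. The degree form of Szemer\'edi's regularity lemma \cite{KS} gives a partition $U_0,\dots,U_M$ of $U$ with $M=O(1)$ and a spanning subgraph $\Gamma$ of $G[U]$ with the following properties. We have $|U_0|\le\xi|U|$; the sets $U_1,\dots,U_M$ have equal size and are independent in $\Gamma$; each pair of them is $\xi$-regular in $\Gamma$ with density $0$ or more than $2\xi$; and each vertex is incident with at most $3\xi|U|$ edges of $G[U]$ not in $\Gamma$.

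Suppose that $A,B$ are disjoint and joined by at most $k^{3/2}$ edges of $\Gamma$. If $(U_i,U_j)$ has positive density, then $|A\cap U_i|\le\xi|U_i|$ or $|B\cap U_j|\le\xi|U_j|$, since otherwise there are $\Omega(k^2)$ such edges. So $U_0$, together with those sets $A\cap U_i$ and $B\cap U_i$ that have size at most $\xi|U_i|$, meets all edges between $A$ and $B$. These are at most $3\xi|U|\le\eta k$ vertices, so $\Gamma$ is $\eta$-thick.

Put $\kappa'=\lceil\kappa-\eta k\rceil$. Delete edges of $G[U]$ not in $\Gamma$ for as long as the graph stays $\kappa'$-connected. Every degree remains at least $\kappa-3\eta k/4>\kappa'$. The surviving edges of $G[U]$ not in $\Gamma$ are critical, so they form a forest by Theorem~\ref{mader}(i).
\end{proof}

\begin{lemma}\label{reroute}
Let $J=\Gamma\cup T$ with $\Gamma$ $\eta$-thick, and let $E\subseteq E(J)\setminus E(T)$ with $|E|\le k^{3/2}$. If $J$ has $q$ disjoint $P$--$Q$ paths, then $J-E$ has at least $q-\eta k$.
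\end{lemma}
\begin{proof}
Let $S$ meet all $P$--$Q$ paths in $J-E$. Let $A$ be the set of vertices reachable from $P\setminus S$ in $J-E-S$, and let $B=V(J)\setminus(A\cup S)$. All edges between $A$ and $B$ belong to $E$, so at most $\eta k$ vertices meet them all. Together with $S$ these vertices meet all $P$--$Q$ paths in $J$. Thus $|S|\ge q-\eta k$, and Menger's theorem applies.
\end{proof}

\section{Linking Almost All Pairs}\label{s:almost}

Given a forest $T$, call a set of vertices \emph{convex} if its intersection with each component of $T$ is empty or induces a subtree. We first turn a linkage into a well-spread family of random convex sets.

\begin{lemma}\label{walks}
Let $J=\Gamma\cup T$ have at most $Ck$ vertices, where $\Gamma$ is $\eta$-thick and $T$ is a spanning forest whose components have at most $L=\lceil C/\eta\rceil$ vertices. Suppose that $J$ has $q$ disjoint $P$--$Q$ paths. Then there are random convex sets $X_y$ $(y\in P)$ of size at most $L$, each either empty or the vertex set of a walk from $y$ to $Q$ that avoids $P\setminus\{y\}$, such that
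\begin{enumerate}
\item $\sum_y\Pr(X_y\ne\emptyset)\ge q-3\eta k$,
\item $\sum_y\Pr(v\in X_y)\le1$ for every vertex $v$,
\item $\Pr(v\in X_y)=o(1)$ if $v$ and $y$ are in different components of $T$, and
\item $\sum_y\Pr(u,v\in X_y)=o(1)$ if $u$ and $v$ are in different components of $T$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $m=\lfloor k^{1/3}\rfloor$. Repeated use of Lemma~\ref{reroute} gives $m$ families, each of at least $q-\eta k$ disjoint $P$--$Q$ paths, such that no edge outside $T$ is used by two families. Direct the paths from $P$ to $Q$, and let $c(v)$ be the number of families that use $v$.

For each $y\in P$, start a walk at $y$ with probability $c(y)/m$. At a vertex $v\notin Q$ the walk picks one of the $c(v)$ families uniformly and follows its next edge. It stops on reaching $Q$. Counted with multiplicity, no directed edge enters $P$ and exactly $c(v)$ enter each $v\notin P$. By induction on the number of steps, the expected number of visits to $v$, summed over all walks, is at most $c(v)/m$.

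Abort a walk if it visits a vertex with $c(v)<\sqrt m$, or makes $L$ visits to vertices without reaching $Q$, or moves along an edge outside $T$ into a component of $T$ that it has already visited. Let $X_y$ be the vertex set of the walk from $y$ if it is started and not aborted, and let $X_y=\emptyset$ otherwise. Then $X_y$ is convex and (ii) holds.

Until a walk is aborted, each step uses any given edge outside $T$ with probability at most $m^{-1/2}$. So, whatever its history, the walk subsequently enters a given component of $T$ along such an edge with probability at most $L^2m^{-1/2}$. This gives (iii). It also gives (iv), by conditioning on the first visit to $\{u,v\}$. Finally, the expected numbers of walks aborted for the three reasons are at most $Ck/\sqrt m$, $Ck/L$, and $CkL^3/\sqrt m$. As $\sum_yc(y)/m\ge q-\eta k$, we obtain (i).
\end{proof}

To round these sets we use Kahn's form of the Frankl--R\"odl--Pippenger theorem.

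\begin{theorem}[\cite{Kahn}]\label{kahn}
For all $L$ and $\theta>0$ there is $\beta>0$ with the following property. Suppose that a hypergraph with edges of size at most $L$ has a fractional matching of total weight $t$, in which the edges containing any two given vertices have total weight at most $\beta$. Then it has a matching of size at least $(1-\theta)t$.
\end{theorem}

Two vertices in the same component of $T$ may violate the hypothesis on pairs. The next lemma shows that this does no harm.

\begin{lemma}\label{round}
Fix $C$ and $L$. Let $T$ be a forest with at most $Ck$ vertices whose components have at most $L$ vertices. Give each nonempty convex set $e$ of size at most $L$ a weight $x_e\ge0$. Suppose that $\sum_{e\ni v}x_e\le1$ for all $v$, and that $\sum_{e\ni u,v}x_e\le\beta=o(1)$ whenever $u,v$ are in different components. Then there are $\sum_ex_e-o(k)$ pairwise disjoint sets of positive weight.
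\end{lemma}
\begin{proof}
The \emph{pieces} of $e$ are its nonempty intersections with components of $T$. For a subtree $\sigma$, let $w_\sigma$ be the total weight of the sets having $\sigma$ as a piece. Root each component and list its subtrees by increasing depth of their top vertex. Every earlier subtree that meets $\sigma$ contains the top vertex of $\sigma$. So we can greedily assign sets $I_\sigma\subseteq[0,1]$ of measure $w_\sigma$ such that intersecting subtrees receive disjoint sets. Independently for each component, pick a uniform point of $[0,1]$ and \emph{select} the subtrees $\sigma$ for which $I_\sigma$ contains it. The selected subtrees are pairwise disjoint.

Fix $\theta>0$ and discard every set that has a piece with $w_\sigma<\theta$. This loses weight at most $\theta2^LCk$. For each remaining $e$, put $y_e=x_e/\prod_\sigma w_\sigma$ if all pieces $\sigma$ of $e$ are selected, and $y_e=0$ otherwise. Then $\E y_e=x_e$ and $y_e\le\theta^{-L}x_e$.

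Let $\lambda_\sigma$ be the sum of $y_e$ over the sets with piece $\sigma$, and condition on $\sigma$ being selected. Then $\lambda_\sigma$ has mean at most $1$. Two of its terms are independent unless the two sets meet a common component other than that of $\sigma$. For a given $e$, the sets related to it in this way have total $x$-weight at most $L^2\beta$. So $\lambda_\sigma$ has variance at most $\theta^{-2L}L^2\beta=o(1)$. It follows that, unconditionally, $\E\sum_\sigma\max\{\lambda_\sigma-1,0\}=o(k)$.

Hence for some outcome we can decrease $y$ to a fractional matching, in a hypergraph whose vertices are the selected subtrees, with total weight at least $\sum_ex_e-\theta2^LCk-o(k)$. Any two selected subtrees lie in edges of total weight at most $\theta^{-L}\beta=o(1)$. Since $\theta$ is arbitrary, Theorem~\ref{kahn} completes the proof.
\end{proof}

\begin{proposition}\label{almost}
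Let $J=\Gamma\cup T$ have at most $Ck$ vertices, where $\Gamma$ is $\eta$-thick and $T$ is a spanning forest.
\begin{enumerate}
\item Suppose that for each $i\in\{1,\dots,k\}$ there are $k$ disjoint $P_i$--$Q_i$ paths. Then for all but $5\eta k$ indices $i$ we can choose one $P_i$--$Q_i$ path so that the chosen paths are disjoint.
\item Suppose that the $2k$ vertices of $Y=\{s_1,t_1,\dots,s_k,t_k\}$ lie in distinct components of $T$, and that at least $k/\eta$ vertices $z\notin Y$ have a $z$--$Y$ fan of size at least $(2-\eta)k$. Then all but $7\eta k$ of the pairs $s_i,t_i$ can be joined by disjoint paths with no internal vertex in $Y$.
\end{enumerate}
\end{proposition}
\begin{proof}
In case (ii), first add the edges $s_it_i$ to $T$, which remains a forest. Put $L=\lceil C/\eta\rceil$. Root $T$, and repeatedly delete a lowest vertex whose current subtree has more than $L$ vertices. This gives a set $D$ with $|D|\le\eta k$ such that the components of $T-D$ have at most $L$ vertices. Let $T'$ be $T-D$ together with the vertices of $D$ as isolated vertices.

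For (i), we may assume $|P_i|=k$. Apply Lemma~\ref{walks} in $J-D$ to $P_i\setminus D$ and $Q_i\setminus D$, with $q\ge(1-\eta)k$, to obtain sets $X^i_y$. Add new isolated vertices $p_1,\dots,p_k$ to $T'$, and for nonempty $X$ give $\{p_i\}\cup X$ the weight $k^{-1}\sum_y\Pr(X^i_y=X)$. The total weight is at least $(1-4\eta)k$, and Lemma~\ref{round} gives the result.

For (ii), choose one of the given vertices $z$ uniformly, and let $\tau$ be its component in $T'$. Delete $D\cup\tau$ and apply Lemma~\ref{walks} to what remains of $Y$ and $N(z)$, with $q\ge(2-2\eta)k-L$. Take the sets $X_y$ to be independent given $z$, and put $X_y=\emptyset$ for deleted $y$. The walks do not use the edges $s_it_i$. Call $e_i=X_{s_i}\cup X_{t_i}\cup\{z\}$ \emph{valid} if $X_{s_i}$ and $X_{t_i}$ are nonempty and the only component of $T'$ meeting both is the one that contains the edge $s_it_i$. A valid $e_i$ is convex, has at most $2L+1$ vertices, is connected in $J$, and meets $Y$ only in $s_i,t_i$. By parts (i) and (iii) of Lemma~\ref{walks}, the expected number of valid sets is at least $(1-5\eta)k-o(k)$.

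Give a set $e$ the weight $(1+\eta)^{-1}\sum_i\Pr(e_i\text{ is valid and equals }e)$. Each vertex is chosen as $z$ with probability at most $\eta/k$, so the weight at each vertex is at most $1$. Now let $u,v$ be in different components of $T'$. The outcomes where one walk contains both contribute weight $o(1)$, by Lemma~\ref{walks}(iv). If one lies in $X_{s_i}$ and the other in $X_{t_i}$, then at least one of them is outside the component of $s_it_i$, so these outcomes contribute $o(1)$ by parts (ii) and (iii). The outcomes with $z\in\{u,v\}$ contribute at most $2\eta/k$. So Lemma~\ref{round} gives at least $(1-7\eta)k$ disjoint valid sets.
\end{proof}

\section{Reservoirs}\label{s:res}

We use the following results of Bollob\'as and Thomason. Part (ii) is the combination of their lemma on dense minors with their linkage theorem.

\begin{theorem}[\cite{BT}]\label{bt}
\leavevmode
\begin{enumerate}
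\item Every $22j$-connected graph is $j$-linked.
\item There is an absolute constant $c_0\ge1$ such that every $2k$-connected graph with a nonempty minor $M$ satisfying $e(M)\ge c_0k|M|$ is $k$-linked.
\end{enumerate}
\end{theorem}

We call a minor as in (ii) \emph{dense}.

We need random vertex sets to inherit connectivity; see \cite{CGK} for general results of this type. In our setting, cuts can be recorded by small dominating sets. Let $W\subseteq U$ be sets of $O(k)$ vertices. A \emph{covering pair for $W$ in $U$} is a pair $(P,Q)$ of disjoint nonempty subsets of $U$, with no edge between them, such that $|P\cup Q|\le\log^2k$ and every vertex of $W$ has a neighbor in $P\cup Q$. There are $e^{o(k)}$ covering pairs. A greedy choice of a dominating set of size $O(\log k)$ shows the following.
\begin{itemize}
\item[$(*)$] Let $A,B\subseteq U$ be disjoint with no edge between them, and suppose that every vertex of $W$ has $\Omega(k)$ neighbors in $A\cup B$. Then for all $x\in A$ and $x'\in B$ there is a covering pair with $x\in P\subseteq A$ and $x'\in Q\subseteq B$.
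\end{itemize}

\begin{lemma}\label{reservoir}
Fix $C$, $c>0$, and $0<p\le1/2$. Let $|F|\le Ck$, and let $W\subseteq V(F)$ be a nonempty set that meets every edge and has size at least $2|F|/3$. Suppose that every vertex of $W$ has degree at least $ck$, and that no set of fewer than $ck$ vertices separates two vertices of $W$. Let $R$ contain each vertex independently with probability $p$. Then whp any $j\le p^3ck/200$ disjoint pairs of vertices of $W$ can be joined by disjoint paths whose internal vertices lie in $R$.
\end{lemma}
\begin{proof}
Put $q=\lfloor p^3ck/8\rfloor$. Consider a covering pair $(P,Q)$ for $W$ in $V(F)$ such that both $P$ and $Q$ meet $W$. There are at least $ck$ internally disjoint paths between a vertex of $P\cap W$ and a vertex of $Q\cap W$. In the interior of each, take a minimal subpath from a vertex with a neighbor in $P$ to a vertex with a neighbor in $Q$. It has no internal vertex in $W$, and so it has at most three vertices. By concentration and a union bound, whp at least $q$ of these short paths lie in $R$, for every such pair. Also whp $|R|\le2|R\cap W|$ and every vertex of $W$ has at least $pck/2$ neighbors in $R$. Assume that all of this holds.

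We claim that if $|S|<q$, then any two vertices $x,x'\in W\setminus S$ are joined by a path with interior in $R\setminus S$. Otherwise $(R\setminus S)\cup\{x,x'\}$ has a partition $A,B$ with $x\in A$, $x'\in B$, and no edge between $A$ and $B$. By $(*)$ we get a covering pair. One of its short paths lies in $R\setminus S$ and joins $A$ to $B$, a contradiction.

The graph $F[R]$ has average degree at least $pck/4\ge4q$, so it has a $q$-connected subgraph $K$ by Theorem~\ref{mader}(ii). Since $W$ meets every edge, $K$ has at least $q$ vertices in $W$. Let $X$ be the union of the $j$ pairs. By the claim and Menger's theorem, $F[R\cup X]$ has $2j$ disjoint $X$--$V(K)$ paths. As $q\ge22j$, their ends can be linked in $K$.
\end{proof}

\section{Pockets}\label{s:pocket}

\begin{definition}
A nonempty set $W\subseteq V(G)$ is a \emph{$\gamma$-pocket} if $|N(W)|\le\gamma|W|$.
\end{definition}

The goal of this section is the following. It is important that $\gamma$ does not depend on $C$.

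\begin{proposition}\label{pocket}
For every $\eps$ there is $\gamma>0$ such that the following holds for every $C$ and all large $k$. Let $G$ be $(2+\eps)k$-connected and let $Y=\{s_1,t_1,\dots,s_k,t_k\}$ be a set of $2k$ vertices. If $G$ has a $\gamma$-pocket of size at most $Ck$ that is disjoint from $Y$, then $G$ has disjoint paths joining $s_i$ to $t_i$ for all $i$.
\end{proposition}

We need two ways to improve a pocket.

\begin{lemma}\label{hall}
Let $D$ be a positive integer and let $W$ be a $\gamma$-pocket with $\gamma\le1/(2D)$. Then there is a $4D\gamma$-pocket $W'\subseteq W$ such that the vertices of $N(W')\setminus W$ can be assigned pairwise disjoint sets of $D$ neighbors in $W'$.
\end{lemma}
\begin{proof}
Start with $W'=W$. While some $Q\subseteq N(W')\setminus W$ has fewer than $D|Q|$ neighbors in $W'$, remove those neighbors from $W'$. The vertices of $Q$ then leave $N(W')$ for good, so at most $D|N(W)|\le|W|/2$ vertices are removed in total. At the end $|N(W')|\le(D+1)|N(W)|$, and Hall's theorem gives the assignment.
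\end{proof}

We call the assigned vertices \emph{private neighbors}.

\begin{lemma}\label{fans}
For every $\eta$ there is $\gamma>0$ with the following property. Let $W_0$ be a $\gamma$-pocket such that $|N(W)|\ge2k$ for all nonempty $W\subseteq W_0$. Then there is a nonempty $W\subseteq W_0$ such that, for every $Y\subseteq N(W)$ of size $2k$, at least $k/\eta$ vertices $z\in W$ have a $z$--$Y$ fan of size at least $(2-\eta)k$ all of whose edges meet $W$.
\end{lemma}
\begin{proof}
Write $b(W)=|N(W)|/k$ and $w(W)=|W|/k$. Suppose that no subset of $W_0$ is as required.

\begin{claim}\label{split}
Every $W\subseteq W_0$ with $w(W)\ge2/\eta$ has disjoint subsets $W',W''$ such that
\begin{align*}
b(W')&\le b(W)-\eta, & b(W')+b(W'')&\le b(W)+4,\\
w(W')&\ge \frac{\eta\, w(W)}{4b(W)}-2, & w(W')+w(W'')&\ge w(W)-2 .
\end{align*}
\end{claim}
\begin{proof}
Let $F$ be the graph on $N[W]$ formed by the edges that meet $W$. For some $Y$, at least half of the vertices $z\in W$ have no fan of the required size; call them \emph{bad}. For each bad $z$, choose a set $D_z\subseteq V(F)\setminus Y$ containing $z$ with $|N_F(D_z)|$ minimum and, subject to this, with $|D_z|$ minimum. By Menger's theorem, $|N_F(D_z)|<(2-\eta)k$. Since
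\[
N(D_z\cap W)\subseteq N_F(D_z)\cup(D_z\cap N(W)),
\]
we have $|D_z\cap N(W)|\ge\eta k$ and $b(D_z\cap W)\le b(W)-\eta$.

For any sets $A,B$ we have $N_F(A\setminus N_F[B])\subseteq(N_F(A)\setminus B)\cup(A\cap N_F(B))$. This gives the standard inequality
\[
|N_F(A\setminus N_F[B])|+|N_F(B\setminus N_F[A])|\le|N_F(A)|+|N_F(B)|.
\]
Consequently, if $z\notin N_F[D_{z'}]$ and $z'\notin N_F[D_z]$, then the choice of $D_z$ and $D_{z'}$ forces them to be disjoint.

Let $\mu=\max_z|D_z\cap W|$. Each $N_F[D_z]$ contains at most $\mu+2k-1$ bad vertices other than $z$. By Tur\'an's theorem there are at least $|W|/(4(\mu+2k))$ bad vertices whose sets $D_z$ are pairwise disjoint. Each of these sets contains at least $\eta k$ vertices of $N(W)$, so $\mu+2k\ge\eta|W|/(4b(W))$. Take $z$ attaining $\mu$, and put $W'=D_z\cap W$ and $W''=W\setminus N_F[D_z]$. As $N(W'')\subseteq N_F(D_z)\cup(N(W)\setminus D_z)$, all four inequalities hold.
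\end{proof}

Choose $\Lambda$ so large that the first $\lceil6/\eta\rceil$ iterates of $x\mapsto\eta x/24-2$ at $\Lambda$ exceed $2/\eta$. Then no $W\subseteq W_0$ has both $w(W)\ge\Lambda$ and $b(W)\le6$, since repeatedly passing to $W'$ would give a nonempty set with $b\le0$.

Set $\gamma=\eta/(24(\Lambda+2))$. Let $W\subseteq W_0$ be minimal subject to
\begin{equation}\label{inv}
w(W)\ge\Lambda\quad\text{and}\quad b(W)\le\gamma w(W)+5.
\end{equation}
The set $W_0$ qualifies because $w(W_0)\ge2/\gamma$. Since $b(W)>6$, we have $\gamma w(W)>1$ and $b(W)<6\gamma w(W)$. Thus Claim~\ref{split} gives $w(W')\ge\Lambda$. If $w(W'')<\Lambda$, then
\[
b(W')\le\gamma(w(W')+\Lambda+2)+5-\eta\le\gamma w(W')+5,
\]
contrary to minimality. So both $W'$ and $W''$ satisfy the first condition of \eqref{inv}, and both violate the second. Adding gives $b(W)+4>\gamma(w(W)-2)+10$, which contradicts \eqref{inv}.
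\end{proof}

\begin{proof}[Proof of Proposition~\ref{pocket}]
Put $p=\eps/100$, $D=\lceil1/p\rceil$, and $\eta=p^3\eps/10^4$. Let $\gamma$ be sufficiently small in terms of $\eps$. The constants in $O(\gamma)$ below depend only on $\eps$. We construct pockets $W_1\supseteq\dots\supseteq W_5$.

\medskip
\emph{Step 1: preparing the pocket.}
The neighborhood of the given pocket is a cut or contains $Y$, so the pocket has at least $2k/\gamma$ vertices. Remove $k$ of them to obtain a $2\gamma$-pocket $W_1$, and put $U=N[W_1]\cup Y$. By Lemma~\ref{forest} we may replace $G$ by a spanning subgraph that is $\kappa$-connected, where $\kappa=\lceil(2+0.9\eps)k\rceil$, and in which $G[U]=\Gamma\cup T$ with $\Gamma$ $\eta$-thick and $T$ a forest. At least $3k$ vertices lie outside $W_1$, so every nonempty subset of $W_1$ has at least $\kappa$ neighbors.

Apply Lemma~\ref{hall} to $W_1$ to obtain a $\gamma'$-pocket $W_2$ with $\gamma'=O(\gamma)$. As in Mader's proof of Theorem~\ref{mader}(ii), we now make a minimal choice: let $W_3$ be a minimal nonempty subset of $W_2$ with
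\[
|N(W_3)\setminus Y|\le\gamma'|W_3|+\eps k/2.
\]
The left side is at least $0.9\eps k$, so $\gamma'|W_3|\ge0.4\eps k$ and $W_3$ is an $O(\gamma)$-pocket. Let $F$ be the graph on $N[W_3]\setminus Y$ formed by the edges of $G-Y$ that meet $W_3$. Suppose that $S$ separates two vertices of $W_3$ in $F$. Split $W_3\setminus S$ into nonempty sets $W',W''$ so that no component of $F-S$ meets both. By minimality,
\[
\gamma'(|W_3|-|S|)+\eps k<|N(W')\setminus Y|+|N(W'')\setminus Y|\le\gamma'|W_3|+\eps k/2+2|S|,
\]
and so $|S|\ge\eps k/5$. Thus $F$ and $W_3$ satisfy the hypotheses of Lemma~\ref{reservoir} with $c=\eps/5$. Finally, apply Lemma~\ref{hall} to $W_3$ to obtain an $O(\gamma)$-pocket $W_4$.

\medskip
\emph{Step 2: setting aside a reservoir.}
Let $R$ contain each vertex of $F$ with probability $p$. For each $u\in N(W_4)\setminus W_3$, let $m(u)$ be a uniformly chosen private neighbor of $u$ in $W_4$. All choices are independent. Let $Z$ consist of $R$ and all the vertices $m(u)$. Then $Z\subseteq N[W_2]\setminus Y$, and each vertex lies in $Z$ with probability at most $2p$. We show that whp
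\begin{equation}\label{survive}
\text{no set of fewer than $2k$ vertices separates two vertices of $U\setminus Z$ in $G-Z$.}
\end{equation}

Fix a covering pair $(P,Q)$ for $W_1$ in $U$. Give a vertex of $G$ the label $P$ if it has a neighbor in $P$, and the label $Q$ if it has a neighbor in $Q$. Every vertex of $W_1$ gets at least one label. If a vertex of $N(W_2)\setminus W_1$ has no label, let it \emph{inherit} one label held by at least $D/2$ of its private neighbors in $W_2$. Now all of $N[W_2]$ is labeled.

Take $\kappa$ internally disjoint paths from a vertex of $P$ to a vertex of $Q$. In the interior of each, take a minimal subpath from label $P$ to label $Q$. Only the ends of these subpaths are labeled, so together they contain at most $2\kappa$ vertices of $W_2$. Hence all but at most $4\kappa/D$ of the ends with an inherited label can be extended to an unused private neighbor with that label. This gives at least $(1-4p)\kappa$ disjoint paths, each joining a vertex with a neighbor in $P$ to a vertex with a neighbor in $Q$, and each having at most four vertices in $N[W_2]$. The expected number of them that avoid $Z$ is at least $(1-12p)\kappa\ge(2+\eps/2)k$. So whp at least $2k$ of them avoid $Z$, for every covering pair.

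Also whp every vertex of $W_1$ has at least $(2+\eps/2)k$ neighbors in $U\setminus Z$. Suppose that these events hold and that $S$ violates \eqref{survive}. Partition $V(G)\setminus(Z\cup S)$ into sets $A,B$ that both meet $U$ and have no edge between them. By $(*)$ there is a covering pair with $P\subseteq A\cap U$ and $Q\subseteq B\cap U$. One of its paths avoids $Z\cup S$ and joins $A$ to $B$. This contradiction proves \eqref{survive}.

\medskip
\emph{Step 3: separating the boundary in the forest.}
Root each component of $T$. Starting at each $u\in N(W_4)$, pass to successive parents for as long as they lie in $W_4\setminus Z$, and let $\Sigma$ be the set of all vertices of $W_4\setminus Z$ reached. Each vertex of $W_4$ lies in $R$ independently with probability $p$, so $\E|\Sigma|\le|N(W_4)|/p$. We can therefore fix an outcome in which $|\Sigma|\le2|N(W_4)|/p$, $|Z\cap W_4|\le|W_4|/2$, and both \eqref{survive} and the conclusion of Lemma~\ref{reservoir} hold.

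Put $G_1=G-Z$ and $W_5=W_4\setminus(Z\cup\Sigma)$. Then $N_{G_1}(W_5)\subseteq N(W_4)\cup\Sigma$, so $W_5$ is an $O(\gamma)$-pocket of $G_1$, and no vertex of $N_{G_1}(W_5)$ has its parent in $W_5$. Let $T'$ be the forest on $U\setminus Z$ formed by the edges of $T-Z$ that meet $W_5$. Every vertex of $T'$ outside $W_5$ is the top vertex of its component. Hence each component of $T'$ has at most one vertex outside $W_5$.

\medskip
\emph{Step 4: linking.}
By \eqref{survive}, and since $Y\subseteq U\setminus Z$, every nonempty subset of $W_5$ has at least $2k$ neighbors in $G_1$. Let $W\subseteq W_5$ be given by Lemma~\ref{fans} in $G_1$. By \eqref{survive} again, $G_1$ has $2k$ disjoint $Y$--$N_{G_1}(W)$ paths $P_y$ $(y\in Y)$. They meet $N_{G_1}[W]$ only in their last vertices, which form a set $Y'$. Let $y^*$ be the last vertex of $P_y$ outside $W_5$, and put $Y^*=\{y^*:y\in Y\}$. Then $Y^*\subseteq N_{G_1}(W_5)$.

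Obtain $J$ from $(\Gamma-Z)\cup T'$ by deleting, for every $y$, the vertices that precede $y^*$ on $P_y$. The $z$--$Y'$ fans from Lemma~\ref{fans} extend backwards along the paths $P_y$ to $z$--$Y^*$ fans. All their edges meet $W_5$, so they lie in $J$. The vertices of $Y^*$ lie in distinct components of $T'$. By Proposition~\ref{almost}(ii), all but $7\eta k$ of the pairs $s_i^*,t_i^*$ can be joined by disjoint paths in $J$ with no internal vertex in $Y^*$.

Each vertex $y^*$ of a remaining pair lies in $W_3$ or in $N(W_4)\setminus W_3$. In the second case we move from $y^*$ to its neighbor $m(y^*)\in W_3\cap Z$. As $7\eta k\le p^3\eps k/1000$, Lemma~\ref{reservoir} joins the resulting pairs through $R$. Together with the initial segments of the paths $P_y$, this gives the required linkage.
\end{proof}

\section{Finding a Pocket}\label{s:find}

We first treat graphs in which many vertices send almost all their edges to a much smaller set. The proof starts with the familiar device of contracting each vertex on the large side into a random neighbor.

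\begin{lemma}\label{unbalanced}
For all $\eps,\gamma$ there are constants $\Lambda,C\ge1$ such that the following holds for large $k$. Suppose that $G$ has no dense minor, that $A,B\subseteq V(G)$ are disjoint and nonempty with $|B|\ge\Lambda|A|$, and that every vertex of $B$ has at least $(2+0.9\eps)k$ neighbors in $A$. Then $G$ has a $(2+\eps/2)k$-connected subgraph $K$ with $3k/\gamma\le|K|\le Ck$.
\end{lemma}
\begin{proof}
Keep exactly $d=\lceil(2+0.9\eps)k\rceil$ edges from each vertex of $B$ to $A$, and no other edges. Let $c(a,a')$ be the number of common neighbors of $a,a'\in A$. Contract each vertex of $B$ into a uniformly chosen neighbor. Then $a$ and $a'$ become adjacent with probability $1-(1-2/d)^{c(a,a')}\ge\frac12\min\{1,c(a,a')/d\}$. As there is no dense minor,
\[
\sum_{\{a,a'\}\subseteq A_0}\min\{1,c(a,a')/d\}\le2c_0k|A_0|\qquad\text{for all }A_0\subseteq A.
\]
Call a pair \emph{heavy} if $c(a,a')\ge d$ and \emph{light} otherwise. We can order $A$ so that, for each $a$, the set $A_a$ of later vertices forming a heavy pair with $a$ has size at most $4c_0k$. Also, the sum of $c(a,a')$ over light pairs is at most $6c_0k^2|B|/\Lambda$.

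Put $q=\lfloor\eps k/10\rfloor$. If $\Lambda$ is large, then at least half of the vertices $b\in B$ have at most $q^2/4$ light pairs in $N(b)$. For such $b$, at least $q/2$ of its first $q$ neighbors $a$ lie in fewer than $q$ of these pairs, and each of them satisfies $|N(b)\cap A_a|\ge d-2q\ge(2+0.7\eps)k$. By averaging, there are $a\in A$ and a set $B'\subseteq B$ of size $\lceil\Lambda q/4\rceil$ whose vertices all have at least $(2+0.7\eps)k$ neighbors in $A_a$.

Start with the bipartite graph $K$ between $A_a$ and $B'$. It has at most $(4c_0+\Lambda)k$ vertices, and its \emph{excess} $e(K)-(2+0.6\eps)k|K|$ is at least $\eps k\Lambda q/40-12c_0k^2$. If a vertex has degree at most $(2+0.6\eps)k$, delete it; the excess does not decrease. If there is no such vertex but $K$ has a cut $S$ with $|S|<(2+\eps/2)k$, write $K=K_1\cup K_2$ with $V(K_1)\cap V(K_2)=S$ and both $K_i-S$ nonempty, and replace $K$ by the side with larger excess. This takes excess $x$ to at least $(x-9k^2)/2$. Each $K_i-S$ contains an edge, hence a vertex of $B'$, and hence more than $\eps k/10$ vertices of $A_a$. So the second operation occurs at most $40c_0/\eps$ times. For $\Lambda$ large the excess stays above $(3k/\gamma)^2$, and the process ends with the required subgraph.
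\end{proof}

The next proof uses sublinear expansion in the spirit of Koml\'os and Szemer\'edi \cite{KSz}, and ball growing as in \cite{LR,PRS}.

\begin{proposition}\label{find}
For all $\eps,\gamma$ there is $C$ such that the following holds for large $k$. Let $G$ be a $(2+\eps)k$-connected graph with at least $Ck$ vertices and no dense minor, and let $Y$ be a set of $2k$ vertices. Then either
\begin{enumerate}
\item $G$ has a $\gamma$-pocket of size at most $Ck$ that is disjoint from $Y$, or
\item $G$ has a $(2+\eps/2)k$-connected subgraph $K$ with $3k/\gamma\le|K|\le Ck$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $\Lambda$ from Lemma~\ref{unbalanced}, and put $\Delta=50c_0\Lambda$, $\beta=\eps/100$, and $\rho=\beta/(4\Delta)$. Let $C$ be large in terms of these constants and those of the lemma. Define $\varphi(x)=\gamma k(x/k)^{0.99}$. Let $W$ be a minimal nonempty subset of $V(G)\setminus Y$ with $|N(W)|\le\varphi(|W|)$; the set $V(G)\setminus Y$ qualifies. As $|N(W)|\ge2k$, we have $|W|\ge k$, so $W$ is a $\gamma$-pocket. Write $n=|W|=rk$. We may assume that $r>C$, since otherwise (i) holds.

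Put $F=G[N[W]]$, so that $|F|\le2n$ and $e(F)\le2c_0kn$. Let $L$ be the set of vertices of $W$ with degree at most $\Delta k$, and let $A=V(F)\setminus L$. Then $|A|\le4c_0n/\Delta+\varphi(n)\le n/(10\Lambda)$. If $e(G[L])<\beta kn$, then at least $n/2$ vertices of $L$ have at most $\eps k/10$ neighbors in $L$, and Lemma~\ref{unbalanced} gives (ii). So assume that
\begin{equation}\label{manyedges}
e(G[L])\ge\beta kn.
\end{equation}
We will construct a dense minor.

\begin{claim}\label{giant}
If $|S|\le3nr^{-0.02}$, then some component of $F-S$ contains all but at most $\rho n$ vertices of $W$.
\end{claim}
\begin{proof}
Otherwise we can split $W\setminus S$ into sets $W',W''$ of size at least $\rho n/2$ so that no component meets both. By the minimality of $W$,
\[
\varphi(|W'|)+\varphi(|W''|)<|N(W')|+|N(W'')|\le\varphi(n)+2|S|\le(1+6r^{-0.01}/\gamma)\varphi(n).
\]
By concavity, the left side is at least $\big((\rho/2)^{0.99}+(1-\rho/2-3r^{-0.02})^{0.99}\big)\varphi(n)$. This is a contradiction for large $r$.
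\end{proof}

Put $\ell=r^{0.03}$. Call a rooted tree in $F$ \emph{good} if it contains all but at most $\rho n$ vertices of $W$ and each of its paths from the root has at most $\ell$ vertices.

\begin{claim}\label{tree}
If $|U|\le nr^{-0.02}$, then $F-U$ contains a good tree.
\end{claim}
\begin{proof}
Start with $F-U$. While the current graph has a vertex of degree at least $\beta k$, take the smallest ball $B$ of positive radius about it with $|N(B)|\le r^{-0.02}|B|$, and delete $N[B]$. Here balls and neighborhoods are taken in the current graph. The ball of radius one has at least $\beta k$ vertices, so $B$ has radius at most $1+2r^{0.02}\ln(2r/\beta)\le\ell-1$.

Let $S$ be the union of $U$ and all the sets $N(B)$. Then $|S|\le3nr^{-0.02}$, and each component of $F-S$ is one of the balls or has maximum degree less than $\beta k$. If the component from Claim~\ref{giant} were of the second kind, then $e(G[L])\le\beta kn/2+\rho n\Delta k$, contrary to \eqref{manyedges}. So it is a ball, and we take its breadth-first search tree.
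\end{proof}

Given a good tree, mark each of its vertices in $L$ independently with probability $r^{0.1}/n$. The paths from the root to the marked vertices are \emph{legs}, and their union with the root is a \emph{spider}. Its expected size is at most $2r^{0.13}$. Put $\pi=2r^{0.15}/n$. For any probability distribution $\lambda$ on $V(F)$, apply Claim~\ref{tree} to $U=\{v:\lambda(v)>r^{0.02}/n\}$. This gives a good tree whose spider has expected $\lambda$-measure at most $\pi$. By the minimax theorem, there is a random good tree whose spider contains each given vertex with probability at most $\pi$.

Take $t=\lfloor1/(4\pi\ell)\rfloor=\lfloor nr^{-0.18}/8\rfloor$ independent copies $S_1,\dots,S_t$ of this spider. Let $K_i$ be the component of $S_i-\bigcup_{h<i}V(K_h)$ that contains the root of $S_i$, or the empty graph if that root has been used. The graphs $K_i$ are disjoint.

Fix $i<j$ and condition on the two underlying trees. Let $X$ count the ordered pairs $(u,v)$ with $uv\in E(G[L])$, $u$ marked for $S_i$, and $v$ marked for $S_j$. By \eqref{manyedges}, at least $\beta kn-2\rho n\Delta k=\beta kn/2$ edges of $G[L]$ have both ends in both trees. Hence $\beta r^{-0.8}\le\E X\le\Delta r^{-0.8}$, and
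\[
\E X^2\le(1+2\Delta r^{-0.9}+\E X)\,\E X\le2\,\E X.
\]
So $\Pr(X>0)\ge\beta r^{-0.8}/2$, and the same holds without the conditioning. The root of $S_j$ lies in $S_i$ with probability at most $\pi\le\beta r^{-0.8}/4$.

Now condition on $S_i$ and $S_j$, and suppose that $X>0$ and the root of $S_j$ is not in $S_i$. Fix a leg of each, ending at adjacent vertices. With probability at least $1-2\ell\pi t\ge1/2$, both legs avoid all the other spiders. Then the first leg lies in $K_i$, and the second starts in $K_j$ and either stays there or runs into $K_i$. In both cases $K_i$ and $K_j$ are adjacent. Thus each pair is adjacent with probability at least $\beta r^{-0.8}/8$, and $G$ has a minor $M$ with $|M|\le t$ and
\[
\frac{e(M)}{|M|}\ge\frac{(t-1)\beta r^{-0.8}}{16}\ge\frac{\beta r^{0.02}}{200}\,k\ge c_0k.
\]
This contradiction completes the proof.
\end{proof}

\section{Proofs of Theorems~\ref{large} and~\ref{general}}\label{s:upper}

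\begin{proof}[Proof of Theorem~\ref{large}]
Take $\gamma$ from Proposition~\ref{pocket} for $\eps/2$, and then $C$ from Proposition~\ref{find}. Let $Y$ be the set of $2k$ vertices to be linked. By Theorem~\ref{bt}(ii) we may assume that $G$ has no dense minor. If outcome (i) of Proposition~\ref{find} holds, then Proposition~\ref{pocket} gives the linkage. Otherwise let $K$ be as in outcome (ii). The complement of any $2k$ vertices of $K$ is a $\gamma$-pocket of $K$, so $K$ is $k$-linked by Proposition~\ref{pocket}. Take $2k$ disjoint $Y$--$V(K)$ paths and link their ends in $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
Let $G$ have the stated connectivity, identify $V(H)$ with its image $X\subseteq V(G)$, and take $C$ from Theorem~\ref{large}.

Suppose first that $|G|\ge Ck$. For each $x\in X$, add $d_H(x)-1$ new vertices with the same neighbors as $x$. This does not decrease the connectivity. The edges of $H$ now correspond to $k$ disjoint pairs that cover $X$ and all the copies. Theorem~\ref{large} links these pairs, and identifying the copies with their originals gives the subdivision.

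Now suppose that $|G|<Ck$. The graph $F=G-X$ is $(1+\eps)k$-connected, and every vertex of $X$ has at least $(1+\eps)k$ neighbors in it. Put $p=\eps/(8C)$ and $\eta=p^3/1000$. Choose $R$ satisfying Lemma~\ref{reservoir} for $W=V(F)$ and $c=1$, such that $|R|\le\eps k/4$ and every vertex of $X$ has at least $pk/2$ neighbors in $R$. By Lemma~\ref{forest}, $F-R$ has a $k$-connected spanning subgraph $J$ that is the union of an $\eta$-thick graph and a forest.

Let $P_i$ and $Q_i$ be the sets of neighbors in $V(J)$ of the two ends of the $i$th edge of $H$. Both have size at least $k$, so $J$ has $k$ disjoint $P_i$--$Q_i$ paths. By Proposition~\ref{almost}(i), all but $5\eta k=p^3k/200$ edges of $H$ can be routed disjointly through $J$. For each end of each remaining edge, greedily choose a different neighbor in $R$, and join these neighbors through $R$.
\end{proof}

\section{The Lower Bound}\label{s:lower}

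Our example is a plane graph with a ladder attached along its boundary. This is the shape of X.~Yu's obstructions for three paths \cite{Yu}, which were used in \cite{EPY} to treat the path with four vertices.

\begin{proof}[Proof of Theorem~\ref{lower}]
Let $A,B$ be a bipartition of $H$ with nonadjacent vertices $a\in A$ and $b\in B$. Note that $m\ge2$. Draw horizontal paths $L_1,\dots,L_{2m}$ from top to bottom, where $|L_1|=4m+|H|$ and $|L_{i+1}|=2m|L_i|$. Join the $j$th vertex of $L_i$ to the $j$th block of $2m$ consecutive vertices of $L_{i+1}$. This gives a $2$-connected plane graph $J$ whose outer cycle contains $L_1$ and $L_{2m}=w_1\cdots w_n$.

Add disjoint sets $Z_0,\dots,Z_n$ of $m-1$ new vertices each, and make $Z_{i-1}\cup Z_i\cup\{w_i\}$ a clique for every $i\in\{1,\dots,n\}$. Join $Z_0$ completely to the first $2m$ vertices of $L_1$, and $Z_n$ completely to the last $2m$. Call the resulting graph $G$. Place $V(H)$ on the other vertices of $L_1$, from left to right in the order $A\setminus\{a\}$, $a$, $b$, $B\setminus\{b\}$.

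\medskip
\emph{The graph $G$ is $2m$-connected.} Let $|S|\le2m-1$. If $S$ contains two of the sets $Z_i$, then it has at most one vertex in $J$. As $J$ is $2$-connected and every new vertex has two neighbors in $J$, the graph $G-S$ is connected.

Otherwise, choose a path $L_h$ disjoint from $S$. The vertices of $L_1$ have disjoint downward paths to $L_h$, so $(Z_0\cup Z_n)\setminus S$ lies in the component of $G-S$ containing $L_h$. At most one $Z_i$ is contained in $S$, so this component contains every $Z_i\setminus S$ and hence all of $L_{2m}-S$. Every other vertex of $J$ has a fan of size $2m$ to $L_{2m}$. So again $G-S$ is connected.

\medskip
\emph{The graph $G$ is not $H$-linked.} Suppose that the subdivision exists. Among its paths that start at $a$, let $Q$ be the one whose first edge is farthest to the right.

Suppose that $Q$ leaves $J$, and that it first does so along an edge from $x\in V(J)$ to $Z_i$. The segment $Q'$ of $Q$ from $a$ to $x$ joins two vertices of the outer cycle, and so divides $J-V(Q')$ into two sides. One side contains $A\setminus\{a\}$ and the second vertices of the other paths from $a$, and its neighbors outside $J$ lie in $Z_0\cup\dots\cup Z_i$. The other side contains $B$, and its neighbors outside $J$ lie in $Z_i\cup\dots\cup Z_n$. So the other $m-1$ paths all meet $Z_i$. Since $Q$ does too and $|Z_i|=m-1$, this is impossible.

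Thus $Q$ lies in $J$, and it ends at a vertex of $B\setminus\{b\}$. By planarity, $Q$ separates $b$ in $J$ from $A\setminus\{a\}$ and from every vertex of $J-V(Q)$ with a neighbor outside $J$. But in $H$ the vertex $b$ has a neighbor in $A\setminus\{a\}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The upper bound is Theorem~\ref{general} with $H=C_k$. For $k\ge4$, Theorem~\ref{lower} applied to the path with $k$ vertices gives a $(2k-2)$-connected graph that is not $k$-ordered. For even $k\ge6$ it applies to $C_k$ itself, and gives a $2k$-connected example.
\end{proof}

\section{Concluding Remarks}\label{s:conc}

Kostochka and G.~Yu asked whether $f(k)<g(k)$ for every $k\ge2$ (see \cite[Section~8]{MWY}). Theorem~\ref{four} confirms this for $k=4$. Since $g(k)\ge3k-2$, Theorem~\ref{main} confirms it for all sufficiently large $k$, in the stronger form $f(k)\le(2/3+o(1))g(k)$.

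Theorem~\ref{general} shows that connectivity $(2+o(1))m$ suffices for every connected graph $H$ with $m$ edges. By Theorem~\ref{lower}, this is asymptotically best possible whenever $H$ is bipartite and not complete bipartite.

We have not determined $f(k)$ exactly. Our upper bound uses the regularity lemma and says nothing about small $k$. The formula $f(k)=2k-1$ suggested by Theorem~\ref{four} fails for every even $k\ge6$, and the exception at $k=4$ reflects the fact that $C_4$ is complete bipartite. We do not know whether $f(k)-2k$ is bounded, but the following seems plausible.

\begin{problem}
Is $f(k)=2k-1$ for odd $k\ge5$ and $f(k)=2k+1$ for even $k\ge6$?
\end{problem}

\end{document}
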